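\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\pb}[1]{\langle#1\rangle}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cost}{\mathrm{cost}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{On Approximate Geometric Transportation in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that solves the transportation and bipartite matching problems for $N$ points of $\R^d$ to within a factor $1+\eps$ in $O(\eps^{-(d+2)}N\log N)$ operations, for arbitrary real coordinates and supplies. The dependence on $N$ is optimal.
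\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge1$ and a norm $|\cdot|$ on $\R^d$. After a linear change of coordinates, we may assume that
\begin{equation}\label{eq:norms}
|x|_\infty\le|x|\le d\,|x|_\infty ,
\end{equation}
as is the case for every $\ell^p$ norm. The letters $C,C_0,c_0,\dots$ stand for positive constants determined by $d$, and $C$ may change from line to line. The cardinality of a set $X$ is written $\#X$.

Let $P\subset\R^d$ be finite. For $\mu,F:P\to\R$, we put $\pb{\mu,F}=\sum_{x}\mu(x)F(x)$, and we let $\Lip(F)$ be the Lipschitz constant of $F$. We call $\mu$ a \underline{supply} if $\sum_x\mu(x)=0$.

A \underline{flow} on $P$ is a finite list $g$ of edges $(x,y,t)$, where $x\ne y$ belong to $P$ and $t\ge0$ is the amount sent from $x$ to $y$. Writing $\delta_x$ for the indicator function of $\{x\}$, we define
\[
\partial g=\sum_{(x,y,t)\in g}t\,(\delta_x-\delta_y),\qquad \cost(g)=\sum_{(x,y,t)\in g}t\,|x-y| .
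\]
A \underline{plan} for $\mu$ is a flow with $\partial g=\mu$ whose edges all satisfy $\mu(x)>0>\mu(y)$. The least cost of a plan is denoted by $\norm\mu$. It is known as the transportation cost, the earth mover's distance, or the $1$-Wasserstein distance.

Our algorithms run on a real RAM. An \underline{operation} is an exact arithmetic operation, a comparison, a memory access, or an evaluation of the norm. We use neither randomness nor the floor function of a real number.

\begin{problem}\label{problem}
Given a set $P\subset\R^d$ of $N\ge2$ points, a supply $\mu$ on $P$, and $0<\eps\le1$, compute a plan of cost at most $(1+\eps)\norm\mu$. For fixed $d$ and $\eps$, can this be done in $O(N\log N)$ operations?
\end{problem}

To our knowledge, the best bound available for general inputs is the following one, due to E. Fox and J. Lu.

\begin{theorem}[\cite{FL23}]\label{thm:FL}
For the Euclidean norm, a deterministic algorithm computes such a plan in $O(\eps^{-(d+2)}N\log^5N\log\log N)$ operations.
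\end{theorem}

They save one factor of $\log N$ when $\mu=\pm1$. When the ratio of the largest to the smallest distance in $P$ is polynomial in $N$, a Monte Carlo algorithm of P. Agarwal, S. Raghvendra, P. Shirzadian, and K. Yao \cite{ARSY24} takes time $\eps^{-O(d)}N\log N(\log\log N)^{O(d)}$. For $d\ge2$, we know of no earlier algorithm, randomized or not, that achieves even a constant factor in time $O(N\log N)$.

Our main result answers the question in Problem \ref{problem} affirmatively.

\begin{theorem}\label{thm:main}
Given $P,\mu,\eps$ as in Problem \ref{problem}, we can compute a plan $g$ for $\mu$ with fewer than $N$ edges, and a function $F:P\to\R$ with $\Lip(F)\le1$, such that
\[
\cost(g)\le(1+\eps)\pb{\mu,F}\le(1+\eps)\norm\mu .
\]
The algorithm is deterministic, and the number of operations is at most
\[
C\min\big\{\eps^{-(d+2)}N\log N,\ \ N\log N+\eps^{-72d}N\big\}.
\]
If $\mu$ is integer-valued, then so are the amounts in $g$.
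\end{theorem}

The first bound improves Theorem \ref{thm:FL} for every $\eps$. The second is $O(N\log N)$ as long as $\eps\ge(\log N)^{-1/(72d)}$; we have not tried to optimize this exponent or the constant $C$. When $\mu=\pm1$, the plan is a perfect matching, so the theorem covers geometric bipartite matching.

The order $N\log N$ cannot be lowered for algebraic computation trees, say with the Euclidean norm. Here we allow the input to list a point more than once; our algorithm merges repeated points by sorting. Place supply $1$ at the points $1,\dots,N$ of a line, and supply $-1$ at points $b_1,\dots,b_N$ of the same line. Any multiplicative approximation decides whether $\norm\mu=0$, that is, whether $(b_1,\dots,b_N)$ is a permutation of $(1,\dots,N)$. These permutations form a set with $N!$ components, so M. Ben-Or's theorem \cite{BO83} gives the lower bound $\Omega(N\log N)$.

Theorem \ref{thm:main} rests on the fact that, once the points have been preprocessed, any supply can be handled in linear time.

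\begin{theorem}\label{thm:linear}
Let $P$ and $\eps$ be as in Problem \ref{problem}. After one-time work of at most $CN\log N$ operations, we can answer the following query in at most $C\eps^{-72d}N$ operations: given a supply $\mu$ on $P$, produce a flow $g$ with at most $3N$ edges and a function $F:P\to\R$ such that
\[
\partial g=\mu,\qquad \Lip(F)\le1,\qquad \cost(g)\le(1+\eps)\pb{\mu,F}.
\]
\end{theorem}

We now outline the proof. Its first step resembles the method by which F. Jiang, G. K. Luli, and K. O'Neill \cite{JLO}, building on E. Bierstone and P. Milman \cite{BM07}, lower the finiteness number for smooth selection. They pass to functionals on Whitney fields by linear programming duality, and then use a clustering to shrink the support of a functional while controlling its dual norm. Their constants depend on the number of points, which is harmless because that number is bounded. For fields of order zero, the Whitney seminorm is $\Lip(\cdot)$ and its dual is $\norm\cdot$. We likewise cover $P$ by clusters of bounded size and use duality on each cluster to move $\mu$ onto a much smaller set of reference points.

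We must repeat this reduction an unbounded number of times, so each reduction may lose only a factor close to $1$. To achieve this, the clusters adjust how their supplies are distributed among the reference points, in response to solutions of the reduced problem. The main observation is that each cluster has an intrinsic cost, and that these costs add up to little more than $\norm\mu$ at most. As a result, the number of adjustments does not depend on $N$. The reduced problem is then small enough for the recursion to run in linear time.

Several ingredients have well-known antecedents. Reference points play the role of the portals of S. Arora \cite{Ar98}, and the cost of a cell as a function of the flow through its portals appears in \cite{ANOY14}. Our cutoffs are gentle partitions of unity in the spirit of J. Lee and A. Naor \cite{LN05} and C. Fefferman \cite{F10}. The clusters come from geometric separators \cite{MTTV97,HP11}, applied recursively as in \cite{Fr87}. Repeated calls to a smaller problem are familiar from multigrid methods and from \cite{ST14}. The step that yields the factor $\eps^{-(d+2)}$ is the boosting method of J. Sherman \cite{Sh17} and G. Zuzic \cite{Zu23}.

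The study of Problem \ref{problem} and its matching version includes work of P. Vaidya \cite{Va89}, P. Agarwal and K. Varadarajan \cite{AV04}, P. Indyk \cite{In07}, S. Raghvendra and P. Agarwal \cite{RA20}, and A. Khesin, A. Nikolov, and D. Paramonov \cite{KNP}. See also \cite{AFPVX17,FL22,ACRX22,ARSS22}.

\section{Background and main results}

\subsection{Flows and potentials}

Summing over the edges of a flow $g$ gives
\begin{equation}\label{eq:weak}
|\pb{\partial g,F}|\le\Lip(F)\,\cost(g).
\end{equation}
In particular, $\pb{\mu,F}\le\Lip(F)\norm\mu$ for every supply $\mu$.

If $\emptyset\ne Y\subset X$ and $z:Y\to\R$, the \underline{McShane extension}
\[
x\mapsto\min_{u\in Y}\big(z(u)+\Lip(z)\,|x-u|\big)
\]
extends $z$ to $X$ with the same Lipschitz constant. A function on a single point has Lipschitz constant $0$.

The next two lemmas are standard. We prove them in Section \ref{sec:plans} and in the Appendix, respectively.

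\begin{lemma}\label{lem:plan}
Let $g$ be a flow with $M$ edges on a set of $N\ge2$ points. In $C(M+N)\log N$ operations we can compute a plan for $\partial g$ that has fewer than $N$ edges and cost at most $\cost(g)$. If $\partial g$ is integer-valued, then so are the amounts in the plan.
\end{lemma}

In particular, $\norm{\partial g}\le\cost(g)$ for every flow $g$.

\begin{lemma}\label{lem:exact}
Let $\emptyset\ne Y\subset X\subset\R^d$ with $\#X=b$, and let $\mu:X\to\R$ be arbitrary. In $Cb^4$ operations we can compute a flow $g$ on $X$ with fewer than $b$ edges, and a function $G:X\to\R$, such that
\[
\partial g=\mu\text{ on }X\setminus Y,\qquad G=0\text{ on }Y,\qquad\Lip(G)\le1,\qquad\cost(g)=\pb{\mu,G}.
\]
\end{lemma}

\begin{definition}
Let $\mu$ be a supply on $X$ and let $\Lambda\ge1$. A \underline{$\Lambda$-solution} for $\mu$ is a pair $(g,F)$, consisting of a flow on $X$ and a function on $X$, such that $\partial g=\mu$, $\Lip(F)\le1$, and $\cost(g)\le\Lambda\pb{\mu,F}$. We call $F$ the \underline{potential}.
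\end{definition}

A $\Lambda$-solution satisfies $\norm\mu\le\cost(g)\le\Lambda\norm\mu$. If $\mu$ is a supply and $Y$ is a single point, then Lemma \ref{lem:exact} produces a $1$-solution.

\subsection{Gentle clusterings}

\begin{definition}\label{def:clustering}
A \underline{$(B,\eta)$-clustering} of $P$ consists of a set $Z\subset P$ of \underline{reference points}, a finite list of \underline{clusters} $X_i\subset P$, and weights $\theta_i:P\to[0,1]$, with the following properties. We write $Z_i=Z\cap X_i$.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Each $X_i$ has at most $B$ points, each $Z_i$ is nonempty, and $\sum_i\#X_i\le2\,\#P$.
\item\label{G2} Each $\theta_i$ vanishes outside $X_i$, and $\sum_i\theta_i=1$ on $P$.
\item\label{G3} Let $z:Z\to\R$. Suppose that for each $i$, the function $F_i:X_i\to\R$ agrees with $z$ on $Z_i$ and has $\Lip(F_i)\le L$. Then $\Lip(\sum_i\theta_iF_i)\le(1+\eta)L$.
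\end{enumerate}
\end{definition}

Here and below, a product is understood to be zero wherever its weight vanishes, even if the other factor is undefined there. Clusters may overlap. Note that a $(B,\eta')$-clustering is a $(B,\eta)$-clustering whenever $\eta'\le\eta$.

\subsection{Main technical results}

We need three results. They construct a clustering, reduce a problem to its reference points, and improve a constant factor to $1+\eps$. Throughout the paper,
\[
a=\frac1{2d+1}.
\]

\begin{theorem}\label{thm:clustering}
There are constants $C_0\ge2$ and $C_1$ such that the following holds. If $\#P=N>B\ge C_0$, then in $CN\log N$ operations we can compute a $(B,C_1B^{-a})$-clustering of $P$ with $\#Z\le C_1B^{-a}N$.
\end{theorem}

\begin{theorem}\label{thm:reduction}
Let $\#P=N$, $B\ge2$, $0<\eta\le1/40$, and $1\le\Lambda\le2$. Suppose we are given a $(B,\eta)$-clustering of $P$ with $\#Z\le N/3$, and a subroutine that returns, for any supply on $Z$, a $\Lambda$-solution with at most $3\,\#Z$ edges.

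Then, for any supply on $P$, we can compute a $(1+10\eta)\Lambda$-solution with at most $3N$ edges. We use $T$ calls to the subroutine and $CTB^3N$ further operations, where $T=T(B,\eta)$ satisfies $1\le T\le C\eta^{-4}\log B$.
\end{theorem}

\begin{theorem}\label{thm:boost}
Let $\#P=N\ge2$ and $0<\eps\le1$. Suppose a subroutine returns, for any supply on $P$, a $2$-solution with at most $3N$ edges. Then, for any supply on $P$, we can compute a $(1+\eps)$-solution with at most $C\eps^{-d}N$ edges, using $C\eps^{-2}\log N$ calls and $C\eps^{-(d+2)}N\log N$ further operations.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:linear} via Theorems \ref{thm:clustering} and \ref{thm:reduction}]
For $j\ge0$, set
\[
\eta_j=\frac{\eps}{40\cdot2^j},\qquad B_j=(C_2\eta_j^{-6})^{2d+1},\qquad T_j=T(B_j,\eta_j).
\]
We have $B_j^{-a}=\eta_j^6/C_2$ and $T_j\le C\eta_j^{-4}\log(C_2\eta_j^{-6})$. Thus we can fix $C_2$, depending only on $d$, so large that for all $j$,
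\begin{equation}\label{eq:parameters}
B_j\ge C_0,\qquad T_j\le B_j,\qquad C_1B_j^{-a}\,T_j\le\eta_j .
\end{equation}

The one-time work is as follows. Let $P_0=P$, and write $N_j=\#P_j$. As long as $N_j>B_j$, apply Theorem \ref{thm:clustering} to $P_j$ with $B=B_j$, and let $P_{j+1}$ be the set of reference points. By \eqref{eq:parameters}, we obtain a $(B_j,\eta_j)$-clustering of $P_j$, and
\begin{equation}\label{eq:shrink}
T_jN_{j+1}\le\eta_jN_j .
\end{equation}
In particular $N_{j+1}\le N_j/40$. The construction therefore ends at some level $s$ with $N_s\le B_s$, after at most $CN\log N$ operations.

We answer a query on $P_s$ exactly, by Lemma \ref{lem:exact}. For $j<s$, we answer a query on $P_j$ by Theorem \ref{thm:reduction}, with the algorithm for $P_{j+1}$ as the subroutine. By downward induction on $j$, this yields a $\Lambda_j$-solution with at most $3N_j$ edges, where
\[
\Lambda_j=\prod_{j\le l<s}(1+10\eta_l)\le e^{\eps/2}\le1+\eps\le2 .
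\]

One query on $P_0$ generates $T_0\cdots T_{j-1}$ queries on $P_j$. Apart from its recursive calls, each of these costs at most $CB_j^4N_j$ operations; this includes the case $j=s$. By \eqref{eq:shrink},
\[
T_0\cdots T_{j-1}N_j\le\eta_0\cdots\eta_{j-1}N\le2^{-j(j-1)/2}N .
\]
Also $B_j^4\le C(2^j/\eps)^{24(2d+1)}\le C(2^j/\eps)^{72d}$. The total number of operations is thus at most
\[
C\eps^{-72d}N\sum_{j\ge0}2^{72dj-j(j-1)/2}\le C\eps^{-72d}N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} via Theorems \ref{thm:linear} and \ref{thm:boost}]
For the bound $C(N\log N+\eps^{-72d}N)$, apply Theorem \ref{thm:linear} and convert the flow into a plan by Lemma \ref{lem:plan}.

For the bound $C\eps^{-(d+2)}N\log N$, apply Theorem \ref{thm:linear} with $1$ in place of $\eps$. After $CN\log N$ operations, we have a subroutine that returns $2$-solutions in $CN$ operations each. Theorem \ref{thm:boost} then gives a $(1+\eps)$-solution with at most $C\eps^{-d}N$ edges, and Lemma \ref{lem:plan} converts its flow into a plan.
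\end{proof}

Theorems \ref{thm:clustering}, \ref{thm:reduction}, and \ref{thm:boost} are proved in Sections \ref{sec:clusters}, \ref{sec:main}, and \ref{sec:boost}, respectively.

\section{Lipschitz norm on clusters}\label{sec:clusters}

We build a clustering by splitting $P$ repeatedly into two overlapping parts. Write $Q(p,r)=\{x:|x-p|_\infty\le r\}$. Every finite set in this section is stored in $d$ lists, one sorted by each coordinate. We sort $P$ once, and obtain the lists for a subset by filtering.

The first lemma is a deterministic version of the separator argument in \cite{HP11}.

\begin{lemma}\label{lem:cube}
Let $\#X=k\ge4\cdot5^d$. In $Ck$ operations we can find $p\in\R^d$ and $r>0$ such that
\[
\#(X\cap Q(p,r))\ge\frac{k}{4\cdot5^d},\qquad\#(X\cap Q(p,2r))\le\frac k2 .
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the largest integer not exceeding $k/(2\cdot5^d)$. Then $\ell\ge2$ and $\ell\ge k/(4\cdot5^d)$. From each sorted list take the coordinates of rank $\ell,2\ell,\dots$, and let $\Gamma$ be the Cartesian product of these $d$ sets. Note that $\#\Gamma\le C$.

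A cube that contains at least $\ell$ points of $X$ contains a point of $\Gamma$. Indeed, each of its coordinate projections contains $\ell$ consecutive entries of the corresponding list.

For $p\in\Gamma$, let $r(p)$ be the $\ell$-th smallest of the numbers $|x-p|_\infty$, $x\in X$. It is positive because $\ell\ge2$, and linear-time selection \cite{BFPRT} finds it in $Ck$ operations. Choose $p\in\Gamma$ to minimize $r=r(p)$. The first inequality follows.

Every cube $Q(q,r')$ with $r'<r/2$ contains fewer than $\ell$ points of $X$. Otherwise it would contain some $p'\in\Gamma$, and then $r(p')\le2r'<r$. Since $Q(p,2r)$ is covered by $5^d$ cubes with $r'=2r/5$, it contains at most $5^d\ell\le k/2$ points of $X$.
\end{proof}

Set $c_0=1/(8\cdot5^d)$ and $\kappa(k)=16d\,k^{-a}$.

\begin{lemma}\label{lem:split}
Let $\#X=k$, where $k$ exceeds a large enough constant. In $Ck$ operations we can compute $\theta:X\to[0,1]$ and a nonempty set $W\subset X$ such that the sets
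\[
X'=\{\theta>0\}\cup W,\qquad X''=\{\theta<1\}\cup W
\]
have the following properties.
\begin{enumerate}
\item Each of $X'$ and $X''$ has at most $(1-c_0)k$ points.
\item $\#W\le\kappa(k)k$ and $\#X'+\#X''\le(1+\kappa(k))k$.
\item If $F':X'\to\R$ and $F'':X''\to\R$ are $L$-Lipschitz and agree on $W$, then $F=\theta F'+(1-\theta)F''$ satisfies $\Lip(F)\le(1+\kappa(k))L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p,r$ from Lemma \ref{lem:cube}. Let $J$ be the largest power of $2$ with $J^{2d+1}\le k$, so that $J>k^a/2$.

Bisect the interval $(r,2r]$ a total of $\log_2J$ times, each time keeping a half that contains $|x-p|_\infty$ for at most half of the remaining $x\in X$. The number of remaining points decreases geometrically, so this takes $Ck$ operations. We end with an interval $(\rho,\rho+w]$, where $w=r/J$, that contains $|x-p|_\infty$ for at most $k/J$ points $x\in X$. Define
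\[
\theta(x)=\min\Big\{1,\ \max\Big\{0,\ \frac{\rho+w-|x-p|_\infty}{w}\Big\}\Big\}.
\]
Then $\theta=1$ on $Q(p,r)$, $\theta=0$ outside $Q(p,2r)$, and $\Lip(\theta)\le1/w$ by \eqref{eq:norms}.

Divide $Q(p,2r)$ into $J^{2d}$ cells of side $4r/J^2$. Form $W$ by choosing one point of $X$ from each cell that contains one. To locate the points in their cells, merge each sorted list with the subdivision points of that coordinate. Since $J^{2d}\le k$, this again takes $Ck$ operations. We have $\#W\le J^{2d}\le k/J$. By \eqref{eq:norms}, each point of $X\cap Q(p,2r)$ lies within distance $h=4dr/J^2$ of $W$.

Now $X'\subset Q(p,2r)$, so $\#X'\le k/2$. Also $\#X''\le k-2c_0k+k/J\le(1-c_0)k$ for large $k$. This proves (1). The set $X'\cap X''=\{0<\theta<1\}\cup W$ has at most $2k/J$ points, which gives (2).

To prove (3), let $x,y\in X$ with $\theta(x)\ge\theta(y)$. Then
\begin{align*}
F(x)-F(y)={}&\theta(y)\big(F'(x)-F'(y)\big)+(1-\theta(x))\big(F''(x)-F''(y)\big)\\
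&+(\theta(x)-\theta(y))\big(F'(x)-F''(y)\big).
\end{align*}
The three weights are nonnegative and sum to $1$, and each difference is defined when its weight is positive. The first two differences are at most $L|x-y|$ in absolute value. If the third weight is positive, then $x\in Q(p,2r)$, so some $u\in W$ has $|x-u|\le h$. Since $F'(u)=F''(u)$,
\[
|F'(x)-F''(y)|\le L|x-u|+L|u-y|\le L|x-y|+2Lh .
\]
The third weight is at most $|x-y|/w$. Hence $|F(x)-F(y)|\le(1+2h/w)L|x-y|$, and $2h/w=8d/J\le\kappa(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clustering}]
Starting from $P$, apply Lemma \ref{lem:split} to every set with more than $B$ points. We obtain a binary tree. Write $X_v$ for the set at a node $v$ and $k_v$ for its size. At an internal node, write $W_v$ for the set $W$.

The clusters are the sets at the leaves, and $Z$ is the union of the $W_v$. We give the root the weight $1$. If a node has weight $\omega$, its children $X'$ and $X''$ receive the weights $\omega\theta$ and $\omega(1-\theta)$. The $\theta_i$ are the weights at the leaves, extended by zero. Then \ref{G2} holds. Each leaf contains the set $W_v$ of its parent, so each $Z_i$ is nonempty.

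Let $q=(1-c_0)^{-1}$. We say that an internal node $v$ has class $j\ge0$ if $Bq^j<k_v\le Bq^{j+1}$. By Lemma \ref{lem:split}(1), a path from the root meets each class at most once. Define $C_1$ by
\[
\sum_{j\ge0}\kappa(Bq^j)=\tfrac12C_1B^{-a},
\]
and take $C_0$ so large that Lemma \ref{lem:split} applies and $C_1B^{-a}\le1$. Let $\lambda_v$ be the product of $1+\kappa(k_u)$ over the strict ancestors $u$ of $v$. Then
\begin{equation}\label{eq:lambda}
\lambda_v\le\exp(\tfrac12C_1B^{-a})\le1+C_1B^{-a}\le2 .
\end{equation}

By Lemma \ref{lem:split}(2), the quantity $k_v/\lambda_v$ is at least the sum of the corresponding quantities at the two children of $v$. Consequently, if no node of a family is an ancestor of another, then the sizes $k_v$ in that family add up to at most $2N$.

Applied to the leaves, this completes the proof of \ref{G1}. Applied to each class, it gives
\[
\#Z\le\sum_{v\text{ internal}}\kappa(k_v)k_v\le2N\sum_{j\ge0}\kappa(Bq^j)=C_1B^{-a}N .
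\]
At most $C\log N$ classes occur, so the number of operations is at most $CN\log N$.

Finally, let $z$ and $F_i$ be as in \ref{G3}. Working upward from the leaves, define a function $F_v$ on $X_v$ by $F_v=\theta F_{v'}+(1-\theta)F_{v''}$, where $v',v''$ are the children of $v$. By induction, $F_v=z$ on $Z\cap X_v$. In particular, $F_{v'}$ and $F_{v''}$ agree on $W_v$, so Lemma \ref{lem:split}(3) applies at every internal node. The function at the root is $\sum_i\theta_iF_i$. By \eqref{eq:lambda}, its Lipschitz constant is at most $(1+C_1B^{-a})L$.
\end{proof}

\section{Proof of the reduction theorem}\label{sec:main}

In this section we prove Theorem \ref{thm:reduction}. Fix the clustering and a supply $\mu$ on $P$. Supplies on subsets of $P$ are extended by zero.

\subsection{Reducing the support}

Let $\mu_i=\theta_i\mu$, so that $\mu=\sum_i\mu_i$. Apply Lemma \ref{lem:exact} to $\mu_i$ with $X=X_i$ and $Y=Z_i$. We obtain a flow $h_i$ and a function $G_i$. Put
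\[
\sigma_i=\partial h_i,\qquad\nu_i=\mu_i-\sigma_i,\qquad m_i=\cost(h_i)=\pb{\mu_i,G_i}.
\]
Thus $\sigma_i$ is a supply on $X_i$, the function $\nu_i$ vanishes outside $Z_i$, and $\sum_i\nu_i$ is a supply on $Z$. By \eqref{eq:weak},
\begin{equation}\label{eq:sigma}
|\pb{\sigma_i,H}|\le m_i\Lip(H)\quad\text{for all }H:X_i\to\R .
\end{equation}

The number $m_i$ is the intrinsic cost mentioned in the introduction. Every $G_i$ vanishes on $Z_i$, so \ref{G3} applies with $z=0$ and yields
\begin{equation}\label{eq:budget}
\sum_im_i=\Big\langle\mu,\sum_i\theta_iG_i\Big\rangle\le(1+\eta)\norm\mu .
\end{equation}

\subsection{Computing the flow}

For points $u\ne v$, let $e_{uv}=(\delta_u-\delta_v)/|u-v|$, and let $e_{uu}=0$. For any $\phi:Z_i\to\R$,
\begin{equation}\label{eq:vertices}
\min_{u,v\in Z_i}\pb{e_{uv},\phi}=-\Lip(\phi),\qquad\max_{u,v\in Z_i}\pb{e_{uv},\phi}=\Lip(\phi).
\end{equation}
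We allow the $i$-th cluster to change $\nu_i$ by an element of the convex hull of the vectors $R_ie_{uv}$, $u,v\in Z_i$, where
\[
R_i=2m_i/\eta .
\]

Each cluster runs its own copy of the multiplicative weights rule (Lemma \ref{lem:MW} in the Appendix), with action set $Z_i\times Z_i$ and accuracy $\beta=\eta^2$. There are at most $B^2$ actions. We fix an integer $T$ with
\[
72\,\eta^{-4}\log B\le T\le C\eta^{-4}\log B .
\]
For $t=1,\dots,T$, we carry out the following steps.
\begin{enumerate}[label=(S\arabic*)]
\item For each $i$, take the current probability vector $p_i^t$ and set
\[
\tau_i^t=R_i\sum_{u,v\in Z_i}p_i^t(u,v)\,e_{uv}.
\]
\item For each $i$, use Lemma \ref{lem:exact} to compute a $1$-solution $(g_i^t,F_i^t)$ for the supply $\sigma_i-\tau_i^t$ on $X_i$.
\item Call the subroutine to get a $\Lambda$-solution $(\hat g^t,z^t)$ for the supply $\nu^t=\sum_i(\nu_i+\tau_i^t)$ on $Z$.
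\item For each $i$, assign to the action $(u,v)$ the loss $\pb{e_{uv},z^t-F_i^t}\in[-2,2]$, and update $p_i^t$.
\end{enumerate}

Let $g^t$ be the concatenation of $\hat g^t$ and all the $g_i^t$. Then
\[
\partial g^t=\sum_i(\sigma_i-\tau_i^t)+\sum_i(\nu_i+\tau_i^t)=\mu ,
\]
and $g^t$ has at most $2N+3\,\#Z\le3N$ edges. Since $\Lambda\ge1$ and $\pb{\sigma_i-\tau_i^t,F_i^t}=\cost(g_i^t)\ge0$,
\begin{equation}\label{eq:round}
\begin{split}
\Lambda^{-1}\cost(g^t)&\le\sum_i\pb{\sigma_i-\tau_i^t,F_i^t}+\pb{\nu^t,z^t}\\
&=\sum_i\Big(\pb{\sigma_i,F_i^t}+\pb{\nu_i,z^t}+\pb{\tau_i^t,z^t-F_i^t}\Big).
\end{split}
\end{equation}
We output the cheapest of the flows $g^t$, and call it $g$.

Let $F_i$ and $z$ be the averages of $F_i^t$ and $z^t$ over $t$. These functions are $1$-Lipschitz. We measure their disagreement by
\[
s_i=\Lip\big((z-F_i)|_{Z_i}\big).
\]
Lemma \ref{lem:MW} and \eqref{eq:vertices} give
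\[
\frac1T\sum_{t=1}^T\pb{\tau_i^t,z^t-F_i^t}\le R_i(\eta^2-s_i).
\]
By \eqref{eq:budget}, we have $\eta^2\sum_iR_i\le2\eta(1+\eta)\norm\mu\le3\eta\,\cost(g)$. Averaging \eqref{eq:round} over $t$, we conclude that
\begin{equation}\label{eq:average}
\Lambda^{-1}\cost(g)\le\sum_i\Big(\pb{\sigma_i,F_i}+\pb{\nu_i,z}-R_is_i\Big)+3\eta\,\cost(g).
\end{equation}

\subsection{Computing the potential}

We cannot patch the $F_i$ together directly, since they need not agree with $z$. The terms $R_is_i$ in \eqref{eq:average} pay for the necessary correction.

\begin{lemma}\label{lem:correct}
For each $i$, in $C(\#X_i)^2$ operations we can compute $H_i:X_i\to\R$ such that
\[
H_i=z\text{ on }Z_i,\qquad\Lip(H_i)\le1+\eta,\qquad\pb{\sigma_i,H_i}\ge\pb{\sigma_i,F_i}-R_is_i .
\]
\end{lemma}

\begin{proof}
If $s_i\le\eta$, let $H_i$ be the sum of $F_i$ and the McShane extension of $(z-F_i)|_{Z_i}$. Then $\Lip(H_i-F_i)\le s_i$, so $\Lip(H_i)\le1+\eta$. By \eqref{eq:sigma}, $|\pb{\sigma_i,H_i-F_i}|\le m_is_i\le R_is_i$.

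If $s_i>\eta$, let $H_i$ be the McShane extension of $z|_{Z_i}$. Then $\Lip(H_i)\le1$ and $\Lip(H_i-F_i)\le2$. By \eqref{eq:sigma}, $|\pb{\sigma_i,H_i-F_i}|\le2m_i=R_i\eta\le R_is_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Define
\[
F=(1+\eta)^{-2}\sum_i\theta_iH_i .
\]
By \ref{G3}, $\Lip(F)\le1$. Since $\nu_i$ is supported in $Z_i$, where $H_i=z$, we have
\[
(1+\eta)^2\pb{\mu,F}=\sum_i\pb{\mu_i,H_i}=\sum_i\big(\pb{\sigma_i,H_i}+\pb{\nu_i,z}\big).
\]
Combining this with Lemma \ref{lem:correct}, \eqref{eq:average}, and $\Lambda\le2$, we obtain
\[
(1-6\eta)\,\cost(g)\le\Lambda(1+\eta)^2\pb{\mu,F}.
\]
For $\eta\le1/40$, we have $(1+\eta)^2\le(1+10\eta)(1-6\eta)$. Hence $(g,F)$ is a $(1+10\eta)\Lambda$-solution for $\mu$.

We have made $T$ calls to the subroutine. The remaining work in one round is at most $C\sum_i(\#X_i)^4\le CB^3N$, by \ref{G1}. The same bound holds for the work done before the first round and after the last.
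\end{proof}

\section{Boosting and transportation plans}\label{sec:boost}

\subsection{From a constant factor to $1+\eps$}

We follow \cite{Sh17,Zu23}, and include the argument in order to keep track of the work. First we replace the unit ball of $\Lip(\cdot)$ by a polytope with few facets.

\begin{lemma}\label{lem:spanner}
Let $\#P=N\ge2$ and $0<\eta\le1$. In $C(N\log N+\eta^{-d}N)$ operations we can compute a symmetric set $S$ of at most $C\eta^{-d}N$ ordered pairs of distinct points of $P$, such that
\[
\Lip(H)\le(1+\eta)\max_{(u,v)\in S}\pb{e_{uv},H}\quad\text{for all }H:P\to\R .
\]
\end{lemma}

\begin{proof}
We use the well-separated pair decomposition of P. Callahan and S. R. Kosaraju \cite{CK95}. Given $s\ge1$, in $C(N\log N+s^dN)$ operations it produces at most $Cs^dN$ pairs $\{A,A'\}$ of subsets of $P$, each set with a representative point. Any two distinct points of $P$ lie on opposite sides of some pair, and the diameters of $A$ and $A'$ are at most $\mathrm{dist}(A,A')/s$. By \eqref{eq:norms}, the choice of norm affects only the constants.

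Take $s=2+4/\eta$, and let $S$ consist of the pairs of representatives, in both orders. Let $L$ be the maximum in the statement. Suppose $\Lip(H)$ is attained at $x\in A$ and $y\in A'$. Passing from $x$ to $y$ through the two representatives, we find that $\Lip(H)\le\frac2s\Lip(H)+(1+\frac2s)L$. Hence $\Lip(H)\le\frac{s+2}{s-2}L=(1+\eta)L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boost}]
Let $\eta=\eps/10$, and take $S$ from Lemma \ref{lem:spanner}. Call the subroutine on $\mu$, and let $R$ be twice the cost of the flow it returns. Thus $2\norm\mu\le R\le4\norm\mu$.

We run the rule of Lemma \ref{lem:MW} with accuracy $\beta=\eta$. The actions are the elements of $S$ and one idle action. There are at most $N^2$ of them, so $T\le C\eta^{-2}\log N$ rounds suffice.

In round $t$, send the amount $Rp^t(u,v)/|u-v|$ from $u$ to $v$, for each $(u,v)\in S$. Call this flow $h^t$. Obtain from the subroutine a $2$-solution $(\hat g^t,F^t)$ for $\mu-\partial h^t$. Assign the loss $\ell^t(u,v)=1-2\pb{e_{uv},F^t}\in[-1,3]$ to each $(u,v)\in S$, and the loss $0$ to the idle action. The concatenation $g^t$ of $h^t$ and $\hat g^t$ satisfies $\partial g^t=\mu$ and
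\[
\cost(g^t)\le R\sum_{(u,v)\in S}p^t(u,v)+2\pb{\mu-\partial h^t,F^t}=2\pb{\mu,F^t}+R\pb{p^t,\ell^t}.
\]

Let $g$ be the cheapest of the $g^t$, and set
\[
H=\frac2T\sum_{t=1}^TF^t,\qquad L=\max\Big\{1,\max_{(u,v)\in S}\pb{e_{uv},H}\Big\},\qquad F=\frac{H}{(1+\eta)L}.
\]
Then $\Lip(F)\le1$ by Lemma \ref{lem:spanner}. The least average loss of an action is $1-L$, so Lemma \ref{lem:MW} gives
\[
\cost(g)\le L(1+\eta)\pb{\mu,F}-(L-1)R+\eta R .
\]
Since $(1+\eta)\pb{\mu,F}\le2\norm\mu\le R$ and $R\le4\,\cost(g)$, it follows that
\[
\cost(g)\le(1+\eta)\pb{\mu,F}+4\eta\,\cost(g).
\]
As $1+\eta\le(1+10\eta)(1-4\eta)$, the pair $(g,F)$ is a $(1+\eps)$-solution. The flow has at most $C\eps^{-d}N$ edges, and each round takes one call and $C\eps^{-d}N$ further operations.
\end{proof}

\subsection{From flows to plans}\label{sec:plans}

\begin{proof}[Proof of Lemma \ref{lem:plan}]
We first cancel cycles, as in \cite{KP15}. Insert the edges one at a time into a forest. When a new edge closes an undirected cycle, orient the cycle so that its forward edges have total length at most that of its backward edges. There is then at least one backward edge. Let $t$ be the least amount on a backward edge. Add $t$ to the forward amounts, subtract $t$ from the backward amounts, and delete an edge whose amount is now zero. This preserves $\partial g$, does not increase the cost, and restores a forest.

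The dynamic trees of D. Sleator and R. Tarjan \cite{ST83} support linking, cutting, and rerooting, as well as sums, minima, and addition of a constant along a path, in $C\log N$ amortized operations each. We keep separate fields for the edges pointing toward and away from the root, and exchange them when a path is reversed. Each insertion then costs $C\log N$ amortized operations.

Now write $\mu=\partial g$, and root each tree of the forest. Let $\mu_v$ be the sum of $\mu$ over the subtree at $v$. The edge above $v$ carries the amount $|\mu_v|$, and $\mu_v=0$ at a root.

Each point $x$ with $\mu(x)\ne0$ starts with a parcel of signed size $\mu(x)$. We process the vertices from the leaves upward. At $v$, gather its own parcel and those received from its children into two linked lists, one for each sign. While both lists are nonempty, take their first parcels, record an edge of the plan between the points where they started, with the smaller of their absolute sizes as its amount, and reduce both parcels accordingly. Discard exhausted parcels, and pass the remaining list to the parent of $v$.

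The parcels passed up from $v$ have one sign and total absolute size $|\mu_v|$. Thus nothing remains at a root, and by the triangle inequality the plan costs no more than the flow on the forest. Each recorded edge exhausts a parcel, and the last one exhausts two. Hence the plan has fewer than $N$ edges, and this stage takes $CN$ operations. If $\mu$ is integer-valued, all sizes remain integers.
\end{proof}

\appendix

\section{Duality and multiplicative weights}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
Consider the linear program of minimizing $\cost(g)$ over flows on $X$ with $\partial g=\mu$ on $X\setminus Y$. It is feasible and bounded below. Its dual is to maximize $\pb{\mu,G}$ over functions with $G=0$ on $Y$ and $G(x)-G(y)\le|x-y|$ for all $x,y\in X$. By linear programming duality, the two optimal values coincide.

After we identify $Y$ to one vertex, the primal problem is an uncapacitated minimum cost flow problem with at most $b$ vertices and $b^2$ arcs. The strongly polynomial algorithm of J. Orlin \cite{Or93} finds optimal primal and dual solutions in $O(b^3\log b)$ operations. Lemma \ref{lem:plan} then reduces the number of edges below $b$, without changing $\partial g$ or increasing the cost. The case $b=1$ is trivial.
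\end{proof}

The following estimate is classical; see \cite{AHK12}.

\begin{lemma}[Multiplicative weights]\label{lem:MW}
Let $\mathcal A$ be a finite set of actions and let $0<\beta\le1$. Start with $w^1=1$ on $\mathcal A$. In round $t$, let $p^t$ be the probability vector proportional to $w^t$. Let $\ell^t:\mathcal A\to[-3,3]$ be any losses, which may depend on $p^t$, and set $w^{t+1}=w^t\cdot(1-\beta\ell^t/18)$. If $T\ge1$ and $T\ge36\beta^{-2}\log\#\mathcal A$, then
\[
\frac1T\sum_{t=1}^T\pb{p^t,\ell^t}\le\min_{\alpha\in\mathcal A}\frac1T\sum_{t=1}^T\ell^t(\alpha)+\beta .
\]
\end{lemma}

\begin{proof}
Let $\gamma=\beta/18$. In round $t$, the total weight is multiplied by $1-\gamma\pb{p^t,\ell^t}\le\exp(-\gamma\pb{p^t,\ell^t})$. Also $\log(1-s)\ge-s-s^2$ for $|s|\le1/2$. Hence, for each $\alpha$,
\[
-\gamma\sum_t\ell^t(\alpha)-9\gamma^2T\le\log w^{T+1}(\alpha)\le\log\#\mathcal A-\gamma\sum_t\pb{p^t,\ell^t}.
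\]
Divide by $\gamma T$, and note that $9\gamma=\beta/2$ and $\log\#\mathcal A/(\gamma T)\le\beta/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACRX22} P. K. Agarwal, H.-C. Chang, S. Raghvendra, and A. Xiao. Deterministic, near-linear $\eps$-approximation algorithm for geometric bipartite matching. In \emph{Proc. STOC}, 1052--1065, 2022.

\bibitem{AFPVX17} P. K. Agarwal, K. Fox, D. Panigrahi, K. R. Varadarajan, and A. Xiao. Faster algorithms for the geometric transportation problem. In \emph{Proc. SoCG}, 2017. arXiv:1903.08263.

\bibitem{ARSS22} P. K. Agarwal, S. Raghvendra, P. Shirzadian, and R. Sowle. An improved $\eps$-approximation algorithm for geometric bipartite matching. In \emph{Proc. SWAT}, 2022.

\bibitem{ARSY24} P. K. Agarwal, S. Raghvendra, P. Shirzadian, and K. Yao. Fast and accurate approximations of the optimal transport in semi-discrete and discrete settings. In \emph{Proc. SODA}, 2024.

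\bibitem{AV04} P. K. Agarwal and K. R. Varadarajan. A near-linear constant-factor approximation for Euclidean bipartite matching? In \emph{Proc. SoCG}, 2004.

\bibitem{ANOY14} A. Andoni, A. Nikolov, K. Onak, and G. Yaroslavtsev. Parallel algorithms for geometric graph problems. In \emph{Proc. STOC}, 2014. arXiv:1401.0042.

\bibitem{Ar98} S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{J. ACM}, 45:753--782, 1998.

\bibitem{AHK12} S. Arora, E. Hazan, and S. Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory Comput.}, 8:121--164, 2012.

\bibitem{BO83} M. Ben-Or. Lower bounds for algebraic computation trees. In \emph{Proc. STOC}, 80--86, 1983.

\bibitem{BM07} E. Bierstone and P. D. Milman. $C^m$-norms on finite sets and $C^m$ extension criteria. \emph{Duke Math. J.}, 137:1--18, 2007.

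\bibitem{BFPRT} M. Blum, R. W. Floyd, V. Pratt, R. L. Rivest, and R. E. Tarjan. Time bounds for selection. \emph{J. Comput. System Sci.}, 7:448--461, 1973.

\bibitem{CK95} P. B. Callahan and S. R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. \emph{J. ACM}, 42:67--90, 1995.

\bibitem{F10} C. Fefferman. The $C^m$ norm of a function with prescribed jets I. \emph{Rev. Mat. Iberoam.}, 26:1075--1098, 2010.

\bibitem{FL23} E. Fox and J. Lu. A deterministic near-linear time approximation scheme for geometric transportation. In \emph{Proc. FOCS}, 2023. arXiv:2211.03891.

\bibitem{FL22} K. Fox and J. Lu. A near-linear time approximation scheme for geometric transportation with arbitrary supplies and spread. \emph{J. Comput. Geom.}, 13, 2022. arXiv:1907.04426.

\bibitem{Fr87} G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.}, 16:1004--1022, 1987.

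\bibitem{HP11} S. Har-Peled. A simple proof of the existence of a planar separator. arXiv:1105.0103.

\bibitem{In07} P. Indyk. A near linear time constant factor approximation for Euclidean bichromatic matching (cost). In \emph{Proc. SODA}, 2007.

\bibitem{JLO} F. Jiang, G. K. Luli, and K. O'Neill. On the shape fields finiteness principle. arXiv:2010.09827.

\bibitem{KP15} D. Kang and J. Payor. Flow rounding. arXiv:1507.08139.

\bibitem{KNP} A. B. Khesin, A. Nikolov, and D. Paramonov. Preconditioning for the geometric transportation problem. In \emph{Proc. SoCG}, 2019. arXiv:1902.08384.

\bibitem{LN05} J. R. Lee and A. Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160:59--95, 2005.

\bibitem{MTTV97} G. L. Miller, S.-H. Teng, W. Thurston, and S. A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM}, 44:1--29, 1997.

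\bibitem{Or93} J. B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.}, 41:338--350, 1993.

\bibitem{RA20} S. Raghvendra and P. K. Agarwal. A near-linear time $\eps$-approximation algorithm for geometric bipartite matching. \emph{J. ACM}, 67, 2020.

\bibitem{Sh17} J. Sherman. Generalized preconditioning and undirected minimum-cost flow. In \emph{Proc. SODA}, 2017.

\bibitem{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.}, 26:362--391, 1983.

\bibitem{ST14} D. A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 35:835--885, 2014.

\bibitem{Va89} P. M. Vaidya. Geometry helps in matching. \emph{SIAM J. Comput.}, 18:1201--1225, 1989.

\bibitem{Zu23} G. Zuzic. A simple boosting framework for transshipment. In \emph{Proc. ESA}, 2023.

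\end{thebibliography}

\end{document}
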